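\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\varepsilon}

\title{Metric $X_p$ Inequalities in Banach Spaces and the Role of Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $X_p$ inequality for Rademacher chaos holds in a Banach space if and only if the space has nontrivial type and satisfies the linear $X_p$ inequality. If the space also has cotype $2$, the constant has the sharp order $p/\log p$. The metric $X_p$ inequality with sharp scaling parameter follows. Nontrivial type cannot be omitted from this consequence: we construct a coarsely universal space of cotype $2$ in which the sharp scaling fails for every $p\ge2$.
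\end{abstract}

\maketitle

\section{Introduction}

A Banach space $X$ is an $X_p$ Banach space if there is a constant $C$ such that, for all $k\in[n]$ and $x_1,\ldots,x_n\in X$,
\begin{equation}\label{eq:linear}
\Bigg(\frac1{\binom nk}\sum_{|S|=k}\E\Big\|\sum_{j\in S}\e_jx_j\Big\|^p\Bigg)^{1/p}
\le C\Bigg(\frac kn\sum_{j=1}^n\|x_j\|^p+\Big(\frac kn\Big)^{p/2}\E\Big\|\sum_{j=1}^n\e_jx_j\Big\|^p\Bigg)^{1/p}.
\end{equation}
For scalars and $p\ge2$ this inequality is due to Johnson, Maurey, Schechtman and Tzafriri \cite{JMST}, and the best constant has order $p/\log p$ \cite{JSZ}. Naor and Schechtman \cite{NS} turned it into a metric invariant, which they verified for $L^p$ with a scaling parameter of order $n^{3/2}/\sqrt k$. Naor \cite{Naor} reached the optimal order $\sqrt{n/k}$ by proving that every scalar mean-zero function $h$ on the Hamming cube satisfies
\begin{equation}\label{eq:chaos}
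\Bigg(\frac1{\binom nk}\sum_{|S|=k}\|E_{[n]\setminus S}h\|_p^p\Bigg)^{1/p}
\le C\Bigg(\frac kn\sum_{j=1}^n\|\partial_jh\|_p^p+\Big(\frac kn\Big)^{p/2}\|h\|_p^p\Bigg)^{1/p}.
\end{equation}
Areshidze \cite{Areshidze} recently showed that \eqref{eq:chaos} holds with $C\lesssim p/\log p$, and reports there an independent proof by Zhang and Yang.

Inequality \eqref{eq:chaos} is also known in noncommutative $L^p$ spaces \cite{Naor,CCP}, where the martingale Rosenthal inequality is now available with constant $O(p/\log p)$ \cite{JOWZ}. These proofs rely on Riesz transforms or square functions, and they do not apply to a general norm.

Here we determine all Banach spaces in which \eqref{eq:chaos} holds. Let $\mathfrak L_p(X)$ and $\mathfrak C_p(X)$ be the best constants, possibly infinite, in \eqref{eq:linear} and in the $X$-valued form of \eqref{eq:chaos}. The cotype constant $C_2(X)$ and the $K$-convexity constants $K_p(X)$ are recalled in Section~2.

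\begin{theorem}[Rademacher-chaos inequality in Banach spaces]\label{thm:chaos}
Let $X$ be a nonzero Banach space and let $p\ge2$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mathfrak C_p(X)<\infty$ if and only if $X$ is an $X_p$ Banach space of nontrivial type. In that case
$$
\tfrac12\mathfrak L_p(X)\le\mathfrak C_p(X)\lesssim\big(p+K_p(X)\big)\mathfrak L_p(X).
$$
\item If $X$ has cotype $2$ and nontrivial type, then
$$
\frac p{\log p}\lesssim\mathfrak C_p(X)\lesssim C_2(X)K_2(X)\frac p{\log p}.
$$
\end{enumerate}
\end{theorem}

The case $X=\mathbb R$ of (ii) is the main theorem of \cite{Areshidze}. Part (ii) also covers $L^q$ and the Schatten classes $S_q$ for $1<q\le2$.

We use the random-reveal martingale of \cite{Areshidze}, but no vector-valued martingale inequality. Averaging over the order of the revealed coordinates, an idea used in \cite{Areshidze2} for Enflo type, reduces (i) to linear estimates. For (ii) we follow Yurinskii \cite{Yurinskii} and pass to the scalar martingale generated by the norm.

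Naor's reduction then gives the metric $X_p$ inequality at scale $\sqrt{n/k}$ in every $X_p$ Banach space of nontrivial type (Theorem~\ref{thm:metric}). One would like to remove the assumption on type from this statement. We show that this is impossible. Theorem~\ref{thm:counter} provides a space $Z$ of cotype $2$ which satisfies \eqref{eq:linear} with constant $O(p/\log p)$ for all $p\ge2$, but in which the scaling parameter must exceed $\sqrt{n/k}$ by an almost logarithmic factor. For $p=2$ and spaces of cotype $2$ the loss cannot be a power: any scale $(n/k)^{1/2+\eta}$ with $\eta>0$ suffices (Theorem~\ref{thm:almost}). We do not determine the optimal scale for spaces of trivial type when $p>2$.

Every separable metric space embeds coarsely into $Z$. The closest earlier result is that of Cheng and Liu \cite{ChengLiu}, who found, for each $q>2$, a coarsely universal space of cotype $q$. The space $Z$ reaches the endpoint $q=2$. It also gives a negative answer, for $q=2$, to the question of Mendel and Naor \cite{MN} whether cotype $q$ implies metric cotype $q$ at scale $n^{1/q}$. The answer for $q=2$ is known to be positive under nontrivial type \cite{MN}, for $L^1$ \cite{CWX}, and for $S_1$ \cite{JLW}.

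Section~2 fixes notation and recalls the results we quote. Theorem~\ref{thm:chaos} is proved in Section~3, and its metric consequence in Section~4. Section~5 constructs $Z$, and Section~6 proves the upper bound on the scale for $p=2$.

\section{Preliminaries}

\subsection{The Hamming cube and random-reveal martingales}

Banach spaces are real, and $A\lesssim B$ means $A\le CB$ with a universal constant $C$. For a random vector $Y$ we write $\|Y\|_p=(\E\|Y\|^p)^{1/p}$, where the expectation is over all the randomness present.

Let $[n]=\{1,\ldots,n\}$, let $\e$ be uniform on $\Omega_n=\{-1,1\}^n$, and put $\e_S=\sum_{j\in S}\e_je_j$. For $h:\Omega_n\to X$, let $E_Sh$ be the average of $h$ over the coordinates in $S$. Set
$$
h_S=E_{[n]\setminus S}h,\qquad D_jh=h-E_{\{j\}}h,\qquad\partial_jh=2D_jh.
$$
For $j\notin A\subseteq[n]$, let $a_j^A=\E[\e_jh(\e)\mid(\e_i)_{i\in A}]$. Then
\begin{equation}\label{eq:increment}
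h_{A\cup\{j\}}-h_A=\e_ja_j^A=(D_jh)_{A\cup\{j\}},
\qquad\text{so}\qquad
\|h_{A\cup\{j\}}-h_A\|_p\le\|D_jh\|_p.
\end{equation}

Let $\pi$ be a uniform permutation of $[n]$, independent of $\e$. As in \cite{Areshidze}, put
$$
S_r=\{\pi_1,\ldots,\pi_r\},\qquad
\F_r=\sigma(\pi_i,\e_{\pi_i}:i\le r),\qquad
M_r=h_{S_r}(\e)=\E[h(\e)\mid\F_r].
$$
The left side of \eqref{eq:chaos} equals $\|M_k\|_p$.

\subsection{Rosenthal's inequality, cotype and $K$-convexity}

We use Hitczenko's theorem in the following form.

\begin{theorem}[Hitczenko \cite{Hitczenko}]\label{thm:BR}
If $p\ge2$ and $(W_r)_{r=0}^k$ is a real martingale with differences $d_r$, then
$$
\|W_k-W_0\|_p\lesssim\frac p{\log p}\Bigg(\Big\|\sum_{r=1}^k\E[d_r^2\mid\F_{r-1}]\Big\|_{p/2}^{1/2}+\Big(\sum_{r=1}^k\|d_r\|_p^p\Big)^{1/p}\Bigg).
$$
\end{theorem}

The cotype $2$ constant $C_2(X)$ is the least $C$ such that $\sum_j\|x_j\|^2\le C^2\E\|\sum_j\e_jx_j\|^2$ for all finite sequences in $X$. It does not increase on passing to $L^2(\mu;X)$.

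For $1<p<\infty$, let $K_p(X)$ be the supremum over $n$ of the norms of the Rademacher projections $h\mapsto\sum_j\e_j\E[\e_jh]$ on $L^p(\Omega_n;X)$. By Pisier's theorem \cite{Pisier}, $K_p(X)<\infty$ if and only if $X$ has nontrivial type. A space of trivial type contains a $2$-isomorphic copy of every $\ell_1^N$.

If $S$ is a uniform $k$-element subset of $[n]$, independent of $\e$, then
\begin{equation}\label{eq:blocks}
\Big\|\sum_{j\in S}\e_jx_j\Big\|_2\le C_2(X)\sqrt{\frac{2k}n}\,\Big\|\sum_{j=1}^n\e_jx_j\Big\|_2.
\end{equation}
To see this, choose $\lfloor n/k\rfloor\ge n/(2k)$ disjoint $k$-element sets at random. Apply the cotype inequality to the corresponding Rademacher sums, and recall that adding terms to a Rademacher sum does not decrease its $L^2$ norm.

\subsection{Metric $X_p$ inequalities}

Let $x\in\mathbb Z_{2m}^n$, $\e\in\Omega_n$ and a $k$-element set $S\subseteq[n]$ be independent and uniform. The metric $X_p$ inequality of \cite{NS}, with constant $\mathfrak X$ and scaling parameter $m$, asserts that every $f:\mathbb Z_{2m}^n\to X$ satisfies
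\begin{equation}\label{eq:metric}
\|f(x+m\e_S)-f(x)\|_p\le\mathfrak Xm\Bigg(\frac kn\sum_{j=1}^n\|f(x+e_j)-f(x)\|_p^p+\Big(\frac kn\Big)^{p/2}\|f(x+\e)-f(x)\|_p^p\Bigg)^{1/p}.
\end{equation}
For a fixed $B\subseteq[n]$, the vector $2\e_B$ is the sum of $\e$ and $\e_B-\e_{[n]\setminus B}$, both of which are uniform on $\Omega_n$. Hence
\begin{equation}\label{eq:twostep}
\|f(x+2\e_B)-f(x)\|_p\le2\|f(x+\e)-f(x)\|_p.
\end{equation}

\section{Proof of Theorem~\ref{thm:chaos}}

If $k>n/2$, then $\|M_k\|_p\le\|h\|_p\le\sqrt{2k/n}\,\|h\|_p$. Since $\mathfrak L_p(X)\ge2^{-1/p}$, as one sees from $n=k=1$, it suffices to prove the upper bounds for $k\le n/2$. Throughout this section, put
$$
\gamma=\Big(\frac1n\sum_{j=1}^n\|D_jh\|_p^p\Big)^{1/p},
\qquad
Y_r=\sum_{j\in S_k\setminus S_r}\e_ja_j^{S_r}\quad(0\le r<k).
$$

\begin{lemma}\label{lem:average}
For every $h:\Omega_n\to X$ and every $q\ge1$,
$$
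\|M_k-M_0\|_q\le\sum_{r=0}^{k-1}\frac{\|Y_r\|_q}{k-r}.
$$
\end{lemma}

\begin{proof}
By \eqref{eq:increment}, $M_{r+1}-M_r=\e_ja_j^{S_r}$ with $j=\pi_{r+1}$. Given $(S_r,S_k,\e)$, this index is uniform on $S_k\setminus S_r$. Therefore
$$
\E[M_{r+1}-M_r\mid S_k,\e]=\frac1{k-r}\E[Y_r\mid S_k,\e].
$$
Sum over $r$ and use that $M_k-M_0$ is a function of $(S_k,\e)$.
\end{proof}

Given $\F_r$, the vectors $a_j^{S_r}$ are fixed, the signs outside $S_r$ are independent, and $S_k\setminus S_r$ is a uniform $(k-r)$-element subset of $[n]\setminus S_r$. Moreover, $\sum_{j\notin S_r}\e_ja_j^{S_r}$ is the Rademacher projection of $h$, viewed as a function of the unrevealed signs. This fact and \eqref{eq:increment} give
\begin{equation}\label{eq:twobounds}
\Big\|\sum_{j\notin S_r}\e_ja_j^{S_r}\Big\|_p\le K_p(X)\|h\|_p,
\qquad
\E\sum_{j\notin S_r}\|a_j^{S_r}\|^p\le(n-r)\gamma^p.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:chaos}(i)]
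Suppose that $X$ is an $X_p$ Banach space of nontrivial type and that $\E h=0$. Apply \eqref{eq:linear} to $Y_r$, conditionally on $\F_r$. With $i=k-r$, the bounds \eqref{eq:twobounds} and $n-r\ge n/2$ yield
$$
\|Y_r\|_p\le\mathfrak L_p(X)\Big(i^{1/p}\gamma+K_p(X)\sqrt{2i/n}\,\|h\|_p\Big).
$$
Since $\sum_{i\le k}i^{1/p-1}\le pk^{1/p}$ and $\sum_{i\le k}i^{-1/2}\le2\sqrt k$, Lemma~\ref{lem:average} gives
$$
\|M_k\|_p\le\mathfrak L_p(X)\Big(pk^{1/p}\gamma+3K_p(X)\sqrt{k/n}\,\|h\|_p\Big).
$$
This is the required upper bound.

Conversely, testing \eqref{eq:chaos} on linear functions gives $\mathfrak L_p(X)\le2\mathfrak C_p(X)$. To prove that nontrivial type is necessary, it suffices to show that $\mathfrak C_p(\ell_1^N)\to\infty$ as $N\to\infty$.

Let $n=k^2$, and split $[n]$ into blocks $B_1,\ldots,B_k$ of size $k$. Let $u_i$ be the uniform probability measure on $\{-1,1\}^{B_i}$, and define
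$$
h(\e)=\frac1k\big(\delta_{\e|_{B_i}}-u_i\big)_{i=1}^k\in\ell_1^{k2^k}.
$$
Then $\E h=0$, and pointwise $\|h\|\le2$ and $\|\partial_jh\|=2/k$. The $i$th component of $h_S$ has norm $\frac2k(1-2^{-|S\cap B_i|})$, which is at least $1/k$ if $S$ meets $B_i$. For a uniform $k$-element set $S$,
\begin{equation}\label{eq:meet}
\mathbb P(S\cap B_i\ne\emptyset)\ge1-(1-1/k)^k\ge\tfrac12.
\end{equation}
Thus the left side of \eqref{eq:chaos} is at least $1/2$, while the right side is at most $C(2k^{1/p-1}+2k^{-1/2})\le4C/\sqrt k$. Hence $C\ge\sqrt k/8$.
\end{proof}

For (ii), we show that a conditional $L^2$ estimate implies the $L^p$ estimate with the sharp constant. The next lemma holds in every Banach space.

\begin{lemma}\label{lem:extrapolation}
Let $k\le n/2$ and $\E h=0$. Suppose that
\begin{equation}\label{eq:conditional}
\E\big[\|M_k-M_r\|^2\mid\F_r\big]\le A^2\,\frac{k-r}{n-r}\,\E\big[\|h(\e)\|^2\mid\F_r\big]
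\qquad(0\le r<k).
\end{equation}
Then, for every $p\ge2$,
$$
\|M_k\|_p\lesssim\frac p{\log p}\Big(A\sqrt{k/n}\,\|h\|_p+k^{1/p}\gamma\Big).
$$
\end{lemma}

\begin{proof}
Put $V=\|M_k\|$, $W_r=\E[V\mid\F_r]$ and $d_r=W_r-W_{r-1}$. Then $W_k=V$, and $W_0\le A\sqrt{k/n}\,\|h\|_p$ by \eqref{eq:conditional}. Fix $1\le r\le k$ and write $d_r=\psi(\pi_r,\e_{\pi_r})$, where the function $\psi$ is $\F_{r-1}$-measurable.

We first bound the conditional variance. In this paragraph all expectations are conditional on $\F_{r-1}$. Put $t=k-r+1$ and $\psi_i=\psi(\pi_i,\e_{\pi_i})$ for $r\le i\le k$. Each $\psi_i$ has mean zero. Reordering $\pi_r,\ldots,\pi_k$ does not change $V$, so
$$
\E[V\psi_i]=\E[Vd_r]=\E d_r^2.
$$
The numbers $\bar\psi(j)=\frac12(\psi(j,1)+\psi(j,-1))$, $j\notin S_{r-1}$, sum to zero. For $i\ne i'$, the expectation $\E[\psi_i\psi_{i'}]$ is a positive multiple of
$$
\sum_{j\ne j'}\bar\psi(j)\bar\psi(j')=-\sum_j\bar\psi(j)^2\le0.
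$$
Hence $\E(\sum_i\psi_i)^2\le t\,\E d_r^2$, and
$$
t\,\E d_r^2=\E\Big[\big(V-\|M_{r-1}\|\big)\sum_{i=r}^k\psi_i\Big]
\le\big(\E\|M_k-M_{r-1}\|^2\big)^{1/2}\big(t\,\E d_r^2\big)^{1/2}.
$$

Together with \eqref{eq:conditional}, this gives $\E[d_r^2\mid\F_{r-1}]\le\frac{2A^2}n\E[\|h(\e)\|^2\mid\F_{r-1}]$. By the triangle inequality in $L^{p/2}$,
\begin{equation}\label{eq:variance}
\Big\|\sum_{r=1}^k\E[d_r^2\mid\F_{r-1}]\Big\|_{p/2}\le\frac{2A^2k}n\|h\|_p^2.
\end{equation}

We next bound $\|d_r\|_p$. Let $(J,\theta)$ be a pair which, given $\F_{r-1}$, has the law of $(\pi_r,\e_{\pi_r})$ and is independent of $(\pi,\e)$. Put
$$
V^\circ=\big\|h_{S_k\setminus\{\pi_r,J\}}(\e)\big\|.
$$
The pair $(\pi,J)$ is independent of $\e$, and each of $\pi_r$ and $J$ is uniform on $[n]$. Two applications of \eqref{eq:increment} therefore give $\|V-V^\circ\|_p\le2\gamma$.

The variable $V^\circ$ does not involve $\e_{\pi_r}$ or $\theta$. Thus $\E[V^\circ\mid\F_r,J,\theta]=\phi(\pi_r,J)$ for an $\F_{r-1}$-measurable function $\phi$. This function is symmetric, because the conditional law of $S_k\setminus\{i,j\}$ is the same given $\pi_r=i$ as given $\pi_r=j$. Conditioning $V-V^\circ$ on $(\F_r,J,\theta)$, we obtain
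$$
\|W_{r-1}+\psi(\pi_r,\e_{\pi_r})-\phi(\pi_r,J)\|_p\le2\gamma.
$$
The same bound holds with $(\pi_r,\e_{\pi_r})$ and $(J,\theta)$ exchanged. By the symmetry of $\phi$, it follows that $\|d_r-\psi(J,\theta)\|_p\le4\gamma$. Since $\E[\psi(J,\theta)\mid\F_r]=0$, we conclude that $\|d_r\|_p\le4\gamma$. This estimate, \eqref{eq:variance} and Theorem~\ref{thm:BR} prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:chaos}(ii)]
Apply \eqref{eq:blocks} conditionally on $\F_r$, and then \eqref{eq:twobounds} with $p=2$. For $k\le n/2$ this gives
$$
\|Y_r\|_2\le2C_2(X)K_2(X)\sqrt{(k-r)/n}\,\|h\|_2.
$$
By Lemma~\ref{lem:average}, every $h:\Omega_n\to X$ satisfies
$$
\|M_k-M_0\|_2\le4C_2(X)K_2(X)\sqrt{k/n}\,\|h\|_2.
$$
Now condition on $\F_r$ and apply this inequality on the cube of unrevealed coordinates, with $(n-r,k-r)$ in place of $(n,k)$. This is allowed because $k-r\le(n-r)/2$. We obtain \eqref{eq:conditional} with $A=4C_2(X)K_2(X)$, and Lemma~\ref{lem:extrapolation} gives the upper bound.

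The lower bound follows from $\mathfrak L_p(X)\ge\mathfrak L_p(\mathbb R)\gtrsim p/\log p$; see \cite{JSZ,NS}.
\end{proof}

If $h$ is linear, then \eqref{eq:blocks} gives \eqref{eq:conditional} directly, with $A=\sqrt2C_2(X)$ and no assumption on type. Thus every space of cotype $2$ satisfies
\begin{equation}\label{eq:cotypelinear}
\mathfrak L_p(X)\lesssim C_2(X)\frac p{\log p}\qquad(p\ge2).
\end{equation}
This linear estimate can also be deduced from Talagrand's moment inequality \cite{Talagrand}.

\section{Deduction of the metric $X_p$ inequality}

The reduction in \cite{Naor} uses only convexity, so it works for any norm. We repeat it for completeness.

\begin{theorem}[Metric $X_p$ inequality with sharp scaling]\label{thm:metric}
Let $p\ge2$ and let $X$ be an $X_p$ Banach space of nontrivial type. If $k\in[n]$ and $m\ge4\sqrt{n/k}$ is divisible by $4$, then \eqref{eq:metric} holds with $\mathfrak X\lesssim\mathfrak C_p(X)$. If $X$ also has cotype $2$, then $\mathfrak X\lesssim C_2(X)K_2(X)\,p/\log p$.
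\end{theorem}

\begin{proof}
Write $\Delta=\|f(x+\e)-f(x)\|_p$. Fix $S$, let $\theta$ be uniform on $\Omega_n$, and put
$$
g(x)=\E_\theta f(x+2\theta_{[n]\setminus S}),\qquad h^x(\e)=f(x+2\e)-f(x-2\e).
$$
By \eqref{eq:twostep}, $\|f-g\|_p\le2\Delta$. The function $h^x$ has mean zero, and
$$
E_{[n]\setminus S}h^x(\e)=g(x+2\e_S)-g(x-2\e_S).
$$
Splitting $m\e_S$ into $m/4$ equal steps and using translation invariance, we get
$$
\|f(x+m\e_S)-f(x)\|_p\le4\Delta+\frac m4\|E_{[n]\setminus S}h^x\|_p,
$$
where the norms include the average over $x$. In the same way,
$$
\|h^x\|_p\le4\Delta,\qquad\|\partial_jh^x\|_p\le8\|f(x+e_j)-f(x)\|_p.
$$
Take the $L^p$ norm in $S$ and apply \eqref{eq:chaos} for each $x$. Since $4\Delta\le m\sqrt{k/n}\,\Delta$, we obtain \eqref{eq:metric} with $\mathfrak X=1+2\mathfrak C_p(X)\lesssim\mathfrak C_p(X)$.
\end{proof}

\section{Failure of sharp scaling in a space of cotype $2$}

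A map $F$ between metric spaces is a coarse embedding if $\rho(d(x,y))\le d(F(x),F(y))\le\omega(d(x,y))$ for finite nondecreasing functions $\rho,\omega$ with $\rho(t)\to\infty$ as $t\to\infty$.

\begin{theorem}[Failure of sharp scaling]\label{thm:counter}
There is a separable Banach space $Z$ with $C_2(Z)\le20$ and the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mathfrak L_p(Z)\lesssim p/\log p$ for every $p\ge2$.
\item Let $p\ge2$ and $\mathfrak X\ge1$. Let $k$ be sufficiently large in terms of $\mathfrak X$, and let $n=k^2$. If \eqref{eq:metric} holds for all $f:\mathbb Z_{2m}^n\to Z$, then
$$
m\gtrsim\frac1{\mathfrak X}\sqrt{\frac nk}\,\frac{\log k}{(\log\log k)^3}.
$$
\item Every separable metric space embeds coarsely into $Z$.
\end{enumerate}
\end{theorem}

As in \cite{ChengLiu}, the norm will be a weighted sum of seminorms, and the cotype estimate for one seminorm will involve another. The seminorms in \cite{ChengLiu} are free-space norms at different scales. Ours test a measure against a limited number of nested sets.

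Fix a metric space $(\mathcal M,d)$, with closed balls $B(x,\rho)$, and an integer $H\ge2$. Put $L=\lceil\log_2H\rceil$ and
$$
\beta_\ell=H^{2\ell},\qquad q_0=1,\qquad q_{\ell+1}=4\beta_{\ell+1}q_\ell,\qquad Q=q_L,\qquad R=R_H=3Q.
$$
Then $R\ge3$ and $\log R\lesssim(\log H)^3$.

For $0\le\ell\le L$, an \emph{$\ell$-system} is a sequence $\mathcal A=(\mathcal A_1,\ldots,\mathcal A_H)$ such that:
\begin{enumerate}[label=(S\arabic*)]
\item $\mathcal A_s$ is a possibly empty family of at most $\beta_\ell$ disjoint nonempty subsets of $\mathcal M$, each of diameter at most $q_\ell R^s$;
\item if $s<H$ and $A\in\mathcal A_s$, then one member of $\mathcal A_{s+1}$ contains $B(y,QR^s)$ for all $y\in A$.
\end{enumerate}
By (S2), the unions $\bigcup\mathcal A_s$ increase with $s$. For a finitely supported signed measure $\nu$ on $\mathcal M$, with total variation $\|\nu\|_1$, define
$$
N_\ell(\nu)=\max_{\mathcal A}\sum_{s=1}^H\sum_{A\in\mathcal A_s}|\nu(A)|,
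\qquad
|\nu|_H=\|\nu\|_1+\sum_{\ell=0}^L2^{-\ell}N_\ell(\nu),
$$
where $\mathcal A$ ranges over the $\ell$-systems. The maximum exists because $\nu$ takes finitely many values. Each $N_\ell$ is a seminorm, and $N_\ell(\nu)\le H\|\nu\|_1$.

\begin{lemma}\label{lem:distances}
Let $x,y\in\mathcal M$ be distinct. Then $|\delta_x-\delta_y|_H\ge2$. If $d(x,y)>R^H$, then $|\delta_x-\delta_y|_H\ge H$. If $d(x,y)\le R^t$ for an integer $t\ge1$, then $|\delta_x-\delta_y|_H\le6t$.
\end{lemma}

\begin{proof}
The first bound comes from the total variation. For the second, use the $0$-system $\mathcal A_s=\{B(x,R^s/2)\}$. It satisfies (S2) because $\frac12+Q\le R/2$.

For the third, consider any system. Each level contributes at most $2$. Let $s\ge t$ be the first level, if there is one, at which $x$ or $y$ lies in $\bigcup\mathcal A_s$. By (S2), at every later level $x$ and $y$ lie in the same set. So only the levels below $t$ and the level $s$ contribute. Hence $N_\ell(\delta_x-\delta_y)\le2t$, and $|\delta_x-\delta_y|_H\le2+4t$.
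\end{proof}

The next lemma is the main step. It replaces any number of $\ell$-systems by a single $(\ell+1)$-system, up to an error controlled by the total variation. We use Khintchine's inequality in the form $\|v\|_{\ell_2}\le\sqrt2\,\E|\sum_j\e_jv_j|$; see \cite{Szarek}.

\begin{lemma}\label{lem:merge}
Let $0\le\ell<L$, let $\nu_1,\ldots,\nu_n$ be finitely supported, and put $\nu_\e=\sum_j\e_j\nu_j$. Then
$$
\Big(\sum_{j=1}^nN_\ell(\nu_j)^2\Big)^{1/2}\le\sqrt2\,\E\big[6\|\nu_\e\|_1+N_{\ell+1}(\nu_\e)\big].
$$
\end{lemma}

\begin{proof}
Choose $a_j\ge0$ with $\sum_ja_j^2=1$ such that the left side equals $\sum_ja_jN_\ell(\nu_j)$. Let $\mathcal A^j$ be a system attaining $N_\ell(\nu_j)$, and put $U_s^j=\bigcup\mathcal A_s^j$. Define
$$
g_{j,s}=\sum_{A\in\mathcal A_s^j}\operatorname{sign}(\nu_j(A))\mathbf 1_A,
\qquad
G_s=(a_jg_{j,s})_{j=1}^n,
\qquad
G=\sum_{s=1}^HG_s.
$$
Writing $\vec\nu=(\nu_1,\ldots,\nu_n)$, we have
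$$
\sum_ja_jN_\ell(\nu_j)=\sum_y\langle G(y),\vec\nu(\{y\})\rangle.
$$
Put $w_s=\sum_ja_j^2\mathbf 1_{U_s^j}$, so that $\|G_s(y)\|_{\ell_2}^2\le w_s(y)\le1$. The sets $P_s=\{w_s\ge H^{-2}\}$ increase with $s$.

We first build an $(\ell+1)$-system around the sets $P_s$. Put $\rho_s=q_\ell R^s$. Suppose that $\Lambda\subseteq P_s$ is finite and has all mutual distances greater than $\rho_s$. Each member of $\mathcal A_s^j$ contains at most one point of $\Lambda$, so
$$
|\Lambda|H^{-2}\le\sum_{y\in\Lambda}w_s(y)\le\beta_\ell.
$$
There is therefore a maximal such set $\Lambda_s$, and $|\Lambda_s|\le\beta_{\ell+1}$.

Form the intersection graph of the balls $B(z,2\rho_s)$, $z\in\Lambda_s$. Let $\mathcal C_s$ consist of the unions of the balls in its connected components. These sets are disjoint and have diameter at most $4\rho_s\beta_{\ell+1}=q_{\ell+1}R^s$. By maximality, every ball $B(y,\rho_s)$ with $y\in P_s$ lies in one member of $\mathcal C_s$.

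For each $C\in\mathcal C_s$ choose $z_C\in C\cap\Lambda_s$. If $s<H$ and $y\in C$, then $z_C\in P_{s+1}$ and
$$
B(y,QR^s)\subseteq B(z_C,2QR^s)\subseteq B(z_C,\rho_{s+1}).
$$
The last ball lies in one member of $\mathcal C_{s+1}$. Thus $\mathcal C$ is an $(\ell+1)$-system.

Next define
$$
\widetilde G=\sum_{s=1}^{H-1}\sum_{C\in\mathcal C_s}G_{s+1}(z_C)\mathbf 1_C.
$$
We claim that
\begin{equation}\label{eq:error}
\|G(y)-\widetilde G(y)\|_{\ell_2}\le6\qquad(y\in\mathcal M).
\end{equation}
Fix $y$. Let $\sigma$ be the least $s\le H-1$ with $y\in\bigcup\mathcal C_s$, and put $\sigma=H$ if there is none. For $\sigma\le s\le H-1$, let $z_s=z_C$, where $C\in\mathcal C_s$ contains $y$. Then $d(y,z_s)\le QR^s$, and
$$
G(y)-\widetilde G(y)=\sum_{s=1}^{\sigma}G_s(y)+\sum_{s=\sigma}^{H-1}\big(G_{s+1}(y)-G_{s+1}(z_s)\big).
$$For $s<\sigma$ we have $y\notin P_s$, so $\|G_s(y)\|_{\ell_2}\le1/H$. Hence the first sum has norm at most $2$.

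Consider the $j$th coordinate of the second sum. Let $b$ be the least $s$ with $y\in U_s^j$, and put $b=H+1$ if there is none. If $s\ge b$, then (S2) places $y$ and $z_s$ in the same member of $\mathcal A_{s+1}^j$, so the term with index $s$ vanishes. If $s\le b-3$, then $s+2\le H$ and $y\notin U_{s+2}^j$. By (S2), neither $y$ nor $z_s$ lies in $U_{s+1}^j$, so the term vanishes again. Only $s=b-2$ and $s=b-1$ remain, and the $j$th coordinate is at most $4a_j$ in absolute value. The second sum therefore has norm at most $4$, which proves \eqref{eq:error}.

Finally, \eqref{eq:error} and $\|G_{s+1}(z_C)\|_{\ell_2}\le1$ give
$$
\sum_y\langle G(y),\vec\nu(\{y\})\rangle
\le6\sum_y\|\vec\nu(\{y\})\|_{\ell_2}+\sum_{s=1}^{H-1}\sum_{C\in\mathcal C_s}\|\vec\nu(C)\|_{\ell_2}.
$$
Apply Khintchine's inequality to each term. Since $\mathcal C$ is an $(\ell+1)$-system, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
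The inequalities of Minkowski and Khintchine give $(\sum_j\|\nu_j\|_1^2)^{1/2}\le\sqrt2\,\E\|\nu_\e\|_1$. Also $2^{-L}N_L\le\|\cdot\|_1$. Combining these facts with Lemma~\ref{lem:merge} for $\ell<L$, we obtain
\begin{equation}\label{eq:cotype}
\Big(\sum_j|\nu_j|_H^2\Big)^{1/2}
\le\sqrt2\,\E\Big[14\|\nu_\e\|_1+2\sum_{\ell=1}^L2^{-\ell}N_\ell(\nu_\e)\Big]
\le20\,\E|\nu_\e|_H.
\end{equation}

Now let $\mathcal M$ be the countable set of finitely supported integer sequences, with the $\ell_\infty$ metric. Let $Z_H$ be the completion of the finitely supported measures on $\mathcal M$ under $|\cdot|_H$. Let $Z$ be the $\ell_1$-sum of countably many copies of each $Z_H$, $H\ge2$. It is separable. By Minkowski's inequality, \eqref{eq:cotype} passes to $\ell_1$-sums, so $C_2(Z)\le20$. Part (i) now follows from \eqref{eq:cotypelinear}.

For (ii), equip $\mathbb Z_{2m}^k$ with the maximum of the cyclic distances in its coordinates. The map $x\mapsto(d(x,y))_y$ identifies it isometrically with a subset of $\mathcal M$. Write $x\in\mathbb Z_{2m}^n$ as $(x^1,\ldots,x^k)$ with $x^i\in\mathbb Z_{2m}^k$, and define
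$$
f(x)=\frac1k(\delta_{x^1},\ldots,\delta_{x^k})\in\ell_1^k(Z_H)\subseteq Z.
$$
By Lemma~\ref{lem:distances}, $\|f(x+e_j)-f(x)\|\le6/k$ and $\|f(x+\e)-f(x)\|\le6$. The right side of \eqref{eq:metric} is therefore at most $12\mathfrak Xm/\sqrt k$.

If $S$ meets the $i$th block, then adding $m\e_S$ moves $x^i$ by distance $m$. By \eqref{eq:meet} and Lemma~\ref{lem:distances}, the left side of \eqref{eq:metric} is at least $1$, and it is at least $H/2$ if $m>R_H^H$. The first bound gives $m\ge\sqrt k/(12\mathfrak X)>k^{1/4}$ for large $k$. Take
$$
H=\big\lfloor c\log k/(\log\log k)^3\big\rfloor,
$$
where the universal constant $c>0$ is small enough that $R_H^H\le k^{1/4}$. The second bound then gives $m\ge H\sqrt k/(24\mathfrak X)$. Since $\sqrt k=\sqrt{n/k}$, this proves (ii).

For (iii), define $F:\mathcal M\to Z$ by letting $F(x)$ have the component $i^{-2}(\delta_x-\delta_0)$ in one copy of $Z_{2^i}$, for each $i\ge1$. Lemma~\ref{lem:distances} and $R_H\ge3$ show that $F$ is well defined and that
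$$
\|F(x)-F(y)\|\lesssim\log(2+d(x,y)).
$$
The same lemma gives $\|F(x)-F(y)\|\ge2^i/i^2$ once $d(x,y)>(R_{2^i})^{2^i}$. Hence $F$ is a coarse embedding. By Aharoni's theorem \cite{Aharoni}, every separable metric space admits a bi-Lipschitz embedding into $c_0$. Rounding coordinates to the nearest integer embeds $c_0$ coarsely into $\mathcal M$, and (iii) follows.
\end{proof}

The same norms settle the question on metric cotype. Suppose that every $f:\mathbb Z_{2m}^n\to Z$ satisfies
\begin{equation}\label{eq:metriccotype}
\Big(\sum_{j=1}^n\|f(x+me_j)-f(x)\|_2^2\Big)^{1/2}\le\Gamma m\|f(x+\e)-f(x)\|_2,
\end{equation}
with $\e$ uniform on $\{-1,1\}^n$ or on $\{-1,0,1\}^n$. Taking $f(x)=\delta_x\in Z_H$ gives $m\ge\sqrt n/(3\Gamma)$, and then $m\ge H\sqrt n/(6\Gamma)$ whenever $m>R_H^H$. Thus, for fixed $\Gamma$, necessarily $m/\sqrt n\to\infty$.

\section{Almost sharp scaling in spaces of cotype $2$}

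We now show that, for $p=2$, the logarithmic factor in Theorem~\ref{thm:counter} cannot be replaced by a power of $n/k$ in any space of cotype $2$.

\begin{theorem}[Almost sharp scaling]\label{thm:almost}
Let $X$ have cotype $2$, let $r\ge1$ be an integer, and let $k\in[n]$. If $m$ is even and $m\ge(n/k)^{1/2+1/r}$, then every $f:\mathbb Z_{2m}^n\to X$ satisfies
$$
\|f(x+m\e_S)-f(x)\|_2\le3\big(10C_2(X)\big)^r\,m\sqrt{\frac kn}\,\|f(x+\e)-f(x)\|_2.
$$
\end{theorem}

For $k=1$ this is \eqref{eq:metriccotype} at scale $n^{1/2+1/r}$. The best earlier general bound that we know is $n^{3/2}$, due to Giladi, Mendel and Naor \cite{GMN}. We follow the smoothing and approximation scheme of \cite{MN,GMN}, but we smooth only along a random subspace of low dimension.

Let $Y$ be a Banach space, and let $(T_z)_{z\in\mathbb R^n}$ be a strongly continuous group of linear isometries of $Y$. Write $\e\tau$ for the coordinatewise product. For $F\in Y$, put
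$$
\Delta(F)=\sup_{\tau\in[0,1]^n}\|T_{\e\tau}F-F\|_2.
$$

\begin{lemma}\label{lem:tree}
Suppose that $C_2(Y)\le\kappa$, where $\kappa\ge1$. Let $b\ge1$ and $r\ge0$ be integers, and put $N=b^r$. Let $\tau^1,\ldots,\tau^N\in[0,1]^n$ have disjoint supports, and let $j$ be uniform on $[N]$ and independent of $\e$. Then, for all $t\ge0$,
$$
\|T_{t\e\tau^j}F-F\|_2\le(7\kappa)^r\Big(\frac t{\sqrt N}+b\Big)\Delta(F).
$$
\end{lemma}

\begin{proof}
For each $r$ it suffices to treat the case $n=N$ and $\tau^j=e_j$. Indeed, $\mathbb R^N$ acts on $L^2(\Omega_n;Y)$ by letting $s$ act as $T_{\sum_js_j\e\tau^j}$ at the point $\e$. If $F$ is regarded as a constant function, its $\Delta$ for this action is at most $\Delta(F)$.

We argue by induction on $r$, and write $\Delta=\Delta(F)$. The case $r=0$ is the triangle inequality, so let $r\ge1$.

Partition $[N]$ into consecutive intervals of length $b^\ell$, called $\ell$-blocks. The children of an $\ell$-block are the $b$ blocks of length $b^{\ell-1}$ inside it. Let $v_\ell$ be the $\ell$-block containing $j$, and put $u_v=|v|^{-1/2}\e_v$ for every block $v$. For $1\le\ell\le r$, let $U_\ell\subseteq\mathbb R^N$ be the subspace with orthonormal basis
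$$
\{u_w:w\text{ is a child of }v_\ell\}\ \cup\ \bigcup_{\ell<i\le r}\{u_w:w\text{ is a child of }v_i,\ w\ne v_{i-1}\}.
$$
Put $U_{r+1}=\mathbb Ru_{v_r}$. Then $u_{v_\ell}\in U_{\ell+1}$ for $0\le\ell\le r$, and $U_{\ell+1}\subseteq U_\ell$ for $1\le\ell\le r$. The space $U_\ell$ depends on $j$ only through $v_\ell$. It does not change when $\e$ is multiplied by a sign on each child of $v_\ell$.

For a subspace $U$, let $\xi$ be a standard Gaussian vector in $U$, and put $G_UF=\E_\xi T_{\sqrt N\xi}F$. For $u\in U$,
$$
\partial_uG_UF:=\frac d{ds}\Big|_{s=0}T_{su}G_UF=\frac1{\sqrt N}\E_\xi\big[\langle\xi,u\rangle(T_{\sqrt N\xi}F-F)\big].
$$
This expression is linear in $u$. If $u\in U'\subseteq U$, then $\|\partial_uG_UF\|\le\|\partial_uG_{U'}F\|$, because $G_U=G_{U\ominus U'}G_{U'}$ and $G_{U\ominus U'}$ is a contraction.

For $0\le\ell\le r$, set $\Gamma_\ell=\|\partial_{u_{v_\ell}}G_{U_{\ell+1}}F\|_2$. For $\ell=r$ we have $\sqrt N\xi=g\e$ with $g$ a standard Gaussian variable. Hence
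$$
\Gamma_r\le\frac{\E[|g|(|g|+1)]}{\sqrt N}\Delta\le\frac{2\Delta}{\sqrt N}.
$$
For $1\le\ell\le r$, apply the cotype inequality to the $b$ children $w$ of $v_\ell$. The invariance of $U_\ell$ under their signs gives
$$
\Gamma_{\ell-1}^2=\E\,\frac1b\sum_w\|\partial_{u_w}G_{U_\ell}F\|^2
\le\kappa^2\,\E\|\partial_{u_{v_\ell}}G_{U_\ell}F\|^2\le\kappa^2\Gamma_\ell^2.
$$
Since $u_{v_0}=\e_je_j$, we conclude that
\begin{equation}\label{eq:smoothpart}
\|T_{t\e_je_j}G_{U_1}F-G_{U_1}F\|_2\le t\Gamma_0\le2\kappa^r\frac t{\sqrt N}\Delta.
\end{equation}

It remains to compare $G_{U_1}F$ with $F$. In the basis above, the Gaussian shift in $U_1$ is $\sqrt N\xi=z_1+\cdots+z_r$, where
$$
z_\ell=b^{(r-\ell+1)/2}\sum_wg_w\e_w.
$$
The sum runs over the children of $v_\ell$, omitting $v_{\ell-1}$ if $\ell\ge2$. We index the independent standard Gaussian variables $g_w$ by the position of $w$ in $v_\ell$.

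Fix $\ell$, and condition on these variables and on the position of $v_{\ell-1}$ in $v_\ell$. Then $z_\ell$ has the law of $t'\e\tau^i$, where $i$ is uniform among the $b^{r-\ell}$ $\ell$-blocks, $\tau^i\in[0,1]^N$ is supported on the $i$th of them, and $t'=b^{(r-\ell+1)/2}\max_w|g_w|$. The induction hypothesis and the bound $\|\max_w|g_w|\|_2\le\sqrt b$ give
$$
\|T_{z_\ell}F-F\|_2\le2b(7\kappa)^{r-\ell}\Delta.
$$
Therefore
$$
\|G_{U_1}F-F\|_2\le2b\Delta\sum_{\ell=1}^r(7\kappa)^{r-\ell}\le\tfrac13(7\kappa)^rb\Delta.
$$
Adding twice this bound to \eqref{eq:smoothpart} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:almost}]
Let $Y=L^2((\mathbb R/m\mathbb Z)^n\times\{0,1\}^n;X)$, with the uniform probability measure, and let $T_z$ translate the first variable. Put
$$
F(y,\theta)=f(\theta+2\lfloor y\rfloor),
$$
where the integer part is taken coordinatewise. The point $\theta+2\lfloor y\rfloor$ is uniform on $\mathbb Z_{2m}^n$. For $\tau\in[0,1]^n$ we have $\lfloor y+\e\tau\rfloor-\lfloor y\rfloor=\e_B$, where the random set $B$ is independent of $(\e,\lfloor y\rfloor,\theta)$. By \eqref{eq:twostep},
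$$
\Delta(F)\le2\|f(x+\e)-f(x)\|_2.
$$

Let $b=\lfloor(n/k)^{1/r}\rfloor$ and $N=b^r$, so that $2^{-r}n/k\le N\le n/k$. Choose $N$ disjoint $k$-element subsets of $[n]$ uniformly at random. Apply Lemma~\ref{lem:tree} to their indicator vectors with the integer $t=m/2$, and average over the choice. This gives
$$
\|f(x+m\e_S)-f(x)\|_2\le\big(7C_2(X)\big)^r\Big(\frac m{\sqrt N}+2b\Big)\|f(x+\e)-f(x)\|_2.
$$
Since $N^{-1/2}\le2^{r/2}\sqrt{k/n}$ and $b\le m\sqrt{k/n}$, the theorem follows.
\end{proof}

\end{document}
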